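\documentclass[letterpaper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\G}{\mathcal{G}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title[The Nottingham Group in Characteristic 2]{Finite Presentation of the
Nottingham Group in Characteristic $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Nottingham group of a finite field $k$ is the pro-$p$ group of wild
automorphisms of $k((t))$. Ershov proved that it is finitely presented when
$k=\F_p$ and $p$ is odd. The remaining prime is settled here: the group is
finitely presented for every finite field of characteristic $2$, even though
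its graded restricted Lie algebra is not finitely generated.
\end{abstract}
\maketitle

\section{Introduction}

A pro-$p$ group may be given by an action, or by generators and relations,
and it is often hard to pass from the first description to the second. We
study this passage for the wild automorphisms of a local field. Let $k$ be a
finite field of characteristic $p$. The {\em Nottingham group} is the pro-$p$
group
$$\N(k)=t+t^2k[[t]]$$
under composition of power series; see \cite{cam:survey} for a survey. Two
theorems provide the background.

\smallskip
\noindent{\bf Camina's Embedding Theorem}.
Every countably based pro-$p$ group is isomorphic to a closed subgroup of
$\N(\F_p)$ \cite{cam:sub}. Yet $\N(\F_p)$ is finitely generated. So it is
natural to ask whether finitely many relations are enough to define it.

\smallskip
\noindent{\bf Ershov's Theorem}.
For odd $p$ they are: $\N(\F_p)$ is finitely presented as a pro-$p$ group
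\cite{ersh:nott}. The proof uses the graded Lie algebra of the ramification
filtration, which has a basis $e_1,e_2,\ldots$ with
$[e_i,e_j]=(i-j)e_{i+j}$. For odd $p$ this algebra is generated by $e_1$ and
$e_2$.

For $p=2$ every nonzero bracket $[e_i,e_j]$ has odd degree, and every nonzero
square $e_i^{[2]}$ has degree divisible by $4$. So each of
$e_2,e_6,e_{10},\ldots$ is a new generator. Other basic questions about the
group have also needed a separate treatment at this prime; see \cite{heg}.

\smallskip
\noindent{\bf Topic}.
We take up the case that Ershov's theorem leaves out, and that to our
knowledge has remained open: {\em Is the Nottingham group finitely presented
in characteristic $2$?}

\subsection{Cohomological Question, Answer}
For a pro-$p$ group $G$, the dimensions of the continuous cohomology groups
$H^1(G,\F_p)$ and $H^2(G,\F_p)$ are the numbers of generators and of
relations in a minimal presentation \cite[I \S4]{serre}. The second group
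classifies central extensions of $G$ by a group of order $p$. So the question
becomes whether there are only finitely many such extensions.

\begin{thm}\label{main}
Let $k$ be a finite field of characteristic $2$. Then $H^1(\N(k),\F_2)$ and
$H^2(\N(k),\F_2)$ are finite. That is, $\N(k)$ is a finitely presented
pro-$2$ group.
\end{thm}

With the two theorems above, this gives the following.

\begin{cor}
The group $\N(\F_p)$ is finitely presented for every prime $p$. In particular,
a single finitely presented pro-$2$ group, namely $\N(\F_2)$, contains every
countably based pro-$2$ group as a closed subgroup.
\end{cor}

\subsection{Discussion}
$\mbox{ }$

\noindent{\bf Square Roots}.
In characteristic $2$ the derivative of a power series is a square. So the
group acts on half-integral powers of $dt$. On such a module the series
$t(1+u)^2$ acts, to first order, as {\em multiplication} by $1+u$. This is
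what compensates for the defects of the Lie algebra.

\smallskip
\noindent{\bf The Schwarzian}.
The Schwarzian derivative is a fourth power in characteristic $2$. Its fourth
root $r$ is a cocycle, a form of the one used by Sugiyama and Yasuda in their
proof of Belyi's theorem \cite{sy}. The main threat to finite presentation is
a family of Lie algebra cocycles of Virasoro type, of unbounded degree. They
do not come from extensions of the group, because $r^2\,dt$ does not lift
through the Cartier operator. This is the assertion $c=0$ in
Proposition~\ref{cocycle}.

\smallskip
\noindent{\bf Borrowed Techniques}.
The idea of studying a central extension through the graded Lie cocycle of a
filtration is Ershov's \cite{ersh:nott}, \cite{ersh:sl}. We also use an
automorphism that shifts valuations by a known amount to produce elements of
prescribed valuation. This device is familiar from additive Galois module
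theory; see \cite[\S2.2]{elder}.

\smallskip
\noindent{\bf Effectivity}.
The proof uses compactness. It does not give the number of relations.

\subsection{Organization of Paper}
Section 2 studies one family of modules, and \S3 applies the results to
central extensions. Appendix A records the maps between the modules, and
Appendix B constructs the cocycle $r$. The appendixes use only the
definitions in \S2.1 and \S2.2.

\noindent Preliminary Results: In \S2.1 we collect formulas in the group. In
\S2.2 we treat invariant vectors, quadratic forms and operators. In \S2.3 we
determine the cocycles.

\noindent Main Results: After an outline in \S3.1, we form the limit of an
infinite sequence of extensions in \S3.2. The possible limits are determined
in \S3.3, and Theorem~\ref{main} follows in \S3.4.

\section{Preliminary Results}

From now on $k$ is finite of characteristic $2$, $K=k((t))$ and $\N=\N(k)$.
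The valuation of $K$ is $\ord$, and $O(y)$ denotes an element of order at
least $\ord y$. A prime denotes $d/dt$. Note that $x''=0$ for all $x\in K$.

Limits of sequences are taken along a fixed nonprincipal ultrafilter, and
`almost all' refers to this ultrafilter. Since $k$ is finite, a sequence in
$K$ whose orders are bounded below has a limit.

\subsection{Even and Odd Series}
The {\em depth} of $f\in\N$ is $d(f)=\ord(f-t)-1$. Let $\N_i$ be the normal
subgroup of elements of depth at least $i$. Write $f^g=g^{-1}\circ f\circ g$
and $[f,g]=f^{-1}\circ f^g$. The series $f^{-1}\circ g-t$ and $g-f$ have the
same leading term. For $v,v_1\in t^{i+1}k[[t]]$, Taylor expansion gives
\begin{equation}\label{taylor}
\begin{aligned}
(t+v)\circ(t+v_1)&=t+v+v_1+O(t^{2i+1}),\\
(t+v)^g&=t+v(g)/g'+O(t^{2i+1}),\\
(t+v)\circ(t+v)&=t+vv'+O(t^{3i+1}).
\end{aligned}
\end{equation}
We also have the standard commutator formula
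\begin{equation}\label{comm}
[t+\alpha t^{i+1}+\cdots,\ t+\alpha_1t^{j+1}+\cdots]
=t+(i-j)\alpha\alpha_1t^{i+j+1}+\cdots.
\end{equation}

Each $f\in\N$ can be written uniquely as $f=A_f^2+tB_f^2$, with
$A_f\in tk[[t]]$ and $B_f\in1+tk[[t]]$. Then $f'=B_f^2$, and
\begin{equation}\label{AB}
A_{f\circ g}=A_f(g)+A_gB_f(g),\qquad B_{f\circ g}=B_f(g)B_g.
\end{equation}
So there are two closed subgroups,
$$E=\{a_U:=t+U^2\ :\ U\in tk[[t]]\},\qquad
H=\{h_u:=t(1+u)^2\ :\ u\in tk[[t]]\}.$$
Every $f\in\N$ is $a\circ h$ with $h=tB_f^2\in H$ and $a\in E$, and then
$A_f=A_a(h)$.

The {\em index} and the {\em coefficient} of $h_u$ are the order and the
leading coefficient of $u$. The depth of $h_u$ is twice its index. One element
is used throughout:
$$\gamma:=h_t=t+t^3.$$

\begin{lem}\label{H}
Let $h=h_u$ and $h_1=h_{u_1}$ have indices $m$ and $m_1$, and let $h$ have
coefficient $\alpha$.
\begin{enumerate}
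\item $B_{h\circ h_1}=1+u+u_1+O(t^{m+m_1})$.
\item $h\circ h$ has index $2m$ and coefficient $\alpha^2$.
\item $[h,h_1]$ has index at least $m+m_1+\min(m,m_1)$.
\item $B_{h^f}=1+u(f)+O(t^{2m+1})$ for $f\in H$.
\item If $m\geq3$ is odd, $[h,\gamma]$ has index $m+2$ and coefficient
$\alpha$.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{AB}, $B_{h\circ h_1}=(1+u)(1+u_1)+O(t^{m+2m_1})$. This gives
(1)--(3). From $f\circ h^f=h\circ f$ we get $B_f(h^f)B_{h^f}=B_h(f)B_f$. Since
$B_f(h^f)=B_f+O(t^{2m+1})$, we have (4). Finally, for odd $m$ we have
$u(\gamma)=u+\alpha t^{m+2}+\cdots$, and $m+2<2m+1$ when $m\geq3$. So (5)
follows from (4).
\end{proof}

By \eqref{comm} and Lemma~\ref{H}(2),(5), every leading term of depth at least
$7$ is attained by a commutator or a square. So the Frattini subgroup of $\N$
contains $\N_7$, and $H^1(\N,\F_2)$ is finite.

\subsection{Modules of Odd Weight}
For $\mu\in\Z_2$ let $K_\mu=K\,T^\mu$, where the symbol $T^\mu$ plays the role
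of $t^\mu$. For $F\in K$ and $g\in\N$, set
$$(FT^\mu)(g)=F(g)(g/t)^\mu T^\mu,\qquad (FT^\mu)'=(F'+\mu F/t)T^\mu.$$
Also set $\ord(FT^\mu)=\ord F$, $T^\mu T^\nu=T^{\mu+\nu}$ and $T^0=1$. The
chain rule and the estimate
\begin{equation}\label{subst}
x(g)=x+(g-t)x'+O(t^{2d(g)}x)
\end{equation}
hold for $\mu\in\Z$, hence for all $\mu$ by continuity.

For $j\in\Z$, let $D_j(\mu)$ denote $K_\mu$ with the right action
$$x^g=x(g)B_g^{\,j}.$$
One may think of its elements as $x\,(dt)^{j/2}$. Our {\em strategy} rests on
two consequences of \eqref{subst}, both for {\em odd} $j$.

\noindent(1) Elements of $H$ act almost by multiplication:
\begin{equation}\label{mult}
x^{h_u}=x+ux+O(u^2x).
\end{equation}
(2) In particular $x^\gamma-x=tx+O(t^2x)$. So $\gamma-1$ raises every order by
exactly one, and it is bijective on $D_j(\mu)$.

\subsubsection{Invariant Vectors}
The {\em constants} of $K_\mu$ are the elements of $k\,t^{-\mu}T^\mu$ if
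$\mu\in\Z$. If $\mu\notin\Z$, the only constant is $0$. Constants are fixed by
every substitution.

\begin{lem}\label{const}
If $\phi\in K_\mu$ and $\phi(h)=\phi$ for all $h\in H$, then $\phi$ is a
constant.
\end{lem}
\begin{proof}
Call $\mu+i$ an exponent of $\phi$ if $t^iT^\mu$ occurs in $\phi$. Apply
\eqref{subst} to $h=t+t^{2m+1}$ and let $m$ grow. This gives $\phi'=0$, so all
exponents are even. We may assume that $\mu$ is even, because
$T^{\mu+1}\mapsto tT^\mu$ identifies $K_{\mu+1}$ with $K_\mu$. Then $\phi$ has
a square root in $K_{\mu/2}$, which is again fixed by $H$. Repeating the
argument, every exponent of $\phi$ is divisible by every power of $2$. So the
only possible exponent is $0$.
\end{proof}

\subsubsection{Invariant Quadratic Forms}
A biadditive form $\beta$ with values in $\F_2$ is {\em bounded} if
$\beta(x,y)=0$ whenever $\ord x+\ord y$ is large enough. If $\beta\neq0$, its
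{\em top weight} is the largest value $W$ of $\ord x+\ord y$ with
$\beta(x,y)\neq0$. When $\ord x+\ord y=W$, the value $\beta(x,y)$ depends only
on the leading terms of $x$ and $y$.

A {\em bounded quadratic form} is a map $Q$ to $\F_2$ that vanishes on
elements of large order, and whose polar form $Q(x+y)-Q(x)-Q(y)$ is biadditive
and bounded.

\begin{lem}\label{quad}
For odd $j$, an $H$-invariant bounded quadratic form $Q$ on $D_j(\mu)$ is
zero.
\end{lem}
\begin{proof}
Suppose that the polar form $\beta$ is nonzero, with top weight $W$.
Invariance under $\gamma$ gives $\beta(tx,y)=\beta(x,ty)$ when
$\ord x+\ord y=W-1$. Therefore, if $\ord x+\ord y=W$, then
$\beta(x,y)=\beta(t^{-n}x,t^ny)$ for all $n$.

Take $n$ large, and put $x_n=t^{-n}x$ and $u=t^{2n}y/x\in K$. By \eqref{mult},
$x_n^{h_u}=x_n+y_n$, where $y_n$ has the same leading term as $t^ny$. Since
$Q(x_n+y_n)=Q(x_n)$, we find
$$\beta(x,y)=\beta(x_n,y_n)=Q(y_n)=0.$$
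This contradicts the definition of $W$. So $Q$ is additive. It then vanishes
on the image of $\gamma-1$, which is the whole module.
\end{proof}

\subsubsection{Nearly Invariant Operators}

\begin{lem}\label{local}
Let $j$ be odd, let $c\in K_\mu$ be a constant, and let
$Y:D_j(0)\to D_1(\mu)$ be additive. Suppose that there is a $C$ such that, for
all $x\in K$ and $u\in tk[[t]]$,
$$Y(x)=O(t^{-C}x),\qquad Y(x^{h_u})=Y(x)^{h_u}+cu'x+O(t^{-C}u^2x).$$
Then $Y(x)=cx'+\phi x$ for some $\phi\in K_\mu$.
\end{lem}
\begin{proof}
Put $Y_0(x)=Y(x)-cx'$. By \eqref{mult},
$Y_0(ux)=uY_0(x)+O(t^{-C}u^2x)$. Fix $x\neq0$, and apply this to the
factorizations $t^n\cdot x$ and $(t^nx)\cdot1$. We get
$t^nY_0(x)=t^nxY_0(1)+O(t^{2n-C_1})$, with $C_1$ independent of $n$. Letting
$n$ grow gives $Y_0(x)=xY_0(1)$.
\end{proof}

\subsection{Cocycles}
A {\em cocycle} is a continuous map $g\mapsto y_g$ with
$y_{f\circ g}=y_f^{\,g}+y_g$. A {\em coboundary} is a cocycle of the form
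$x^g-x$. Appendix B provides a cocycle $r:\N\to D_1(0)$, with values in
$k[[t]]$, such that
\begin{equation}\label{r}
\ord r_g\geq\frac{d(g)-2}{4},\qquad r_{a_U}=U',\qquad
r_{h_u}^2=\frac{u'}{1+u}+t\Bigl(\frac{u'}{1+u}\Bigr)^2.
\end{equation}

The next two proofs follow one plan. We estimate the cocycle, rescale its
values on deep elements to obtain an additive operator, and show that this
operator determines the cocycle. In both proofs $M$ runs through the powers of
$2$. We write $x\approx x_1$ if $x-x_1=O(t^{2M-C})$ with $C$ independent of
$M$. Note that $(g/t)^M=1+O(t^M)$ for $g\in\N$.

\subsubsection{The Subgroup $H$}

\begin{lem}\label{cocycleH}
Every cocycle $y:H\to D_1(\mu)$ is the sum of a coboundary and $cr$, for some
constant $c\in K_\mu$.
\end{lem}
\begin{proof}
Since $\gamma-1$ is bijective, we may subtract a coboundary and assume that
$y_\gamma=0$.

\smallskip
\noindent{\em Step 1: Estimate the cocycle.}
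Let $h$ have odd index $m\geq3$, and put $h^*=[h,\gamma]$. Evaluating $y$ on
$h\circ h^*=h^\gamma$ gives
\begin{equation}\label{shiftH}
y_{h^*}=y_h^{\,\gamma}-y_h^{\,h^*}=ty_h+O(t^2y_h).
\end{equation}
For $h$ of any index $m$, we have $y_{h\circ h}=y_h^{\,h}+y_h=O(t^my_h)$.

Start with the finitely many elements $h_{\alpha t}$ and $h_{\alpha t^3}$. By
Lemma~\ref{H}(2),(5), these two operations produce an element $h$ of each
index $m$ and each coefficient, with $\ord y_h\geq m/2-C$ for a fixed
$C\geq0$. Every element of index $m$ is a convergent product of such elements
of index at least $m$. So the inequality holds throughout $H$. Since
$h_{u_1}^{-1}\circ h_u$ has index $\ord(u-u_1)$, the cocycle identity gives
\begin{equation}\label{estH}
\ord(y_{h_u}-y_{h_{u_1}})\geq\tfrac12\ord(u-u_1)-C.
\end{equation}

\noindent{\em Step 2: Rescale.}
For $v\in K$ define
$$Z(v)=\lim_M\ t^{-M}y_h,\qquad h=h_{t^{2M}v}.$$
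The limit exists, and $\ord Z(v)\geq\frac12\ord v-C$. By Lemma~\ref{H}(1) and
\eqref{estH}, $Z$ is additive. For $f\in H$ we have
$$y_{h^f}=y_h^{\,f}+y_f-y_f^{\,h^f}\approx y_h^{\,f}.$$
With Lemma~\ref{H}(4) and \eqref{estH}, this gives $Z(v(f))=Z(v)^f$. So $Z$ is
an $H$-map from $D_0(0)$ to $D_1(\mu)$.

On the squares in $D_0(0)$, the operator $\gamma-1$ raises orders by at least
$4$. Applying it $n$ times, we find $\ord Z(v^2)+n\geq\ord v+2n-C$ for all
$n$. So $Z$ kills squares. Hence $Z=Y\circ\varrho$, where
$\varrho(v)=\sqrt{v'}$ is the map of Appendix A and $Y(x)=Z(tx^2)$ is an
$H$-map $D_1(0)\to D_1(\mu)$. By Lemmas~\ref{local} and \ref{const}, $Y$ is
multiplication by a constant $c$.

The same rescaling turns $cr$ into $c\varrho$, by \eqref{r}, and it turns a
coboundary into $0$. After subtracting $cr$ and another coboundary, we may
therefore assume that $y_\gamma=0$ and $Z=0$.

\smallskip
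\noindent{\em Step 3: Return to the cocycle.}
Suppose that $y_h\neq0$ for some $h$ of odd index at least $3$. Iterate
$h\mapsto h^*$ until the index is $2M+1$. The result is an element
$h_M=h_{t^{2M}v_M}$ with $\ord v_M=1$. By \eqref{shiftH}, the order of
$t^{-M}y_{h_M}$ is finite and independent of $M$, so its limit is nonzero. By
\eqref{estH} that limit is $Z(\lim v_M)=0$, a contradiction.

So $y$ vanishes on all elements of index $3$. These generate the normal
subgroup of $H$ consisting of the elements of index at least $3$. Each $y_f$
is then fixed by this subgroup, and so is zero by \eqref{mult}.
\end{proof}

\subsubsection{The Whole Group}
We allow an extra term in the cocycle identity. It will arise in \S3.3.

\begin{prop}\label{cocycle}
Let $c\in K_\mu$ be a constant, and let $y:\N\to D_1(\mu)$ be a continuous map
with
\begin{equation}\label{twisted}
y_{f\circ g}=y_f^{\,g}+y_g+c\,A_gB_g\,r_f(g)^2.
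\end{equation}
Then $c=0$, and $y$ is the sum of a coboundary and $c_1r$ for some constant
$c_1\in K_\mu$.
\end{prop}
\begin{proof}
The extra term vanishes for $g\in H$. By Lemma~\ref{cocycleH} we may subtract
a coboundary and a cocycle $c_1r$, and assume that $y=0$ on $H$. Then
$y_{a\circ h}=y_a^{\,h}$ for $a\in E$ and $h\in H$. We must show that $c=0$
and that $y=0$ on $E$.

\smallskip
\noindent{\em Step 1: Estimate the map.}
Let $a=a_U$. Define $a^*\in E$ and $h\in H$ by
$\gamma\circ a=(a\circ a^*)\circ h$. By \eqref{AB}, $B_h=1+a=1+t+O(t^2)$ and
$A_{a\circ a^*}(h)=U(1+a)$. Therefore $A_{a\circ a^*}=U+tU+O(t^2U)$, and
$$A_{a^*}=tU+O(t^2U).$$
Evaluating $y$ on both sides of the defining equation gives
$y_{a\circ a^*}^{\,h}=y_a+O(cU)$. Now $h^{-1}$ acts as
$x\mapsto x+tx+O(t^2x)$, and $a^*$ acts as $x\mapsto x+O(t^3x)$. So
\eqref{twisted} yields
\begin{equation}\label{shiftE}
y_{a^*}=ty_a+O(t^2y_a)+O(cU).
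\end{equation}

Start with the elements $a_{\alpha t}$, iterate $a\mapsto a^*$, and take
convergent products. This gives $\ord y_f\geq\ord A_f-C$ for $f\in E$, and
hence for all $f\in\N$. If $f\in\N_{2m-1}$, then $\ord A_f\geq m$ and
$x^f=x+O(t^mx)$. So, after enlarging $C$, \eqref{twisted} gives
\begin{equation}\label{estE}
\ord(y_f-y_{f_1})\geq\tfrac12\ord(f-f_1)-C\qquad(f,f_1\in\N).
\end{equation}

\noindent{\em Step 2: Rescale.}
For $x\in D_{-1}(0)$ define
$$Y(x)=\lim_M\ t^{-M}y_a,\qquad a=a_{t^Mx}.$$
The limit exists, and $Y(x)=O(t^{-C}x)$. By \eqref{taylor}, \eqref{r},
\eqref{twisted} and \eqref{estE}, $Y$ is additive.

Fix $h\in H$ and put $\tilde a=a_{t^Mx^h}$. Both $a\circ h$ and
$h\circ\tilde a$ equal $h+t^{2M}x(h)^2+O(t^{4M-C_1})$, with $C_1$ independent
of $M$. By \eqref{estE} and \eqref{twisted},
$$y_a^{\,h}\approx y_{\tilde a}+c\,t^Mx^h\,r_h(\tilde a)^2.$$
In the limit,
\begin{equation}\label{Yeq}
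Y(x)^h=Y(x^h)+c\,r_h^2\,x^h.
\end{equation}
By \eqref{r}, $r_{h_u}^2=u'+O(t^{-1}u^2)$. So Lemma~\ref{local} applies, and
$Y(x)=cx'+\phi x$.

Write $B=B_h$. Then $x^h=x(h)/B$ and $(x^h)'=x'(h)B+x^hB'/B$. Substituting in
\eqref{Yeq}, we get $\phi(h)B^2-\phi=c\,t(B'/B)^2$. With $\psi=t\phi$, this
reads
$$\psi(h)-\psi=c\,(tB'/B)^2.$$
For $B=1+t^m$ it follows that $t^{2m+1}\psi'=c\,m\,t^{2m}+O(t^{4m-C_2})$, with
$C_2$ independent of $m$. Large even $m$ give $\psi'=0$. Large odd $m$ then
give $c=0$. Now $\psi$ is a constant, by Lemma~\ref{const}.

The series $f=t+t^2$ commutes with $a=a_{t^M}=t+t^{2M}$. Hence
$y_a^{\,f}-y_a=y_f^{\,a}-y_f\approx0$. So $Y(1)=\psi/t$ is fixed by $f$. This
forces $\psi=0$, and so $Y=0$.

\smallskip
\noindent{\em Step 3: Return to the map.}
Suppose that $y_a\neq0$ for some $a\in E$. Iterate $a\mapsto a^*$ to reach an
element $a_M=a_{t^Mx_M}$ with $\ord x_M=0$. Since $c=0$, \eqref{shiftE} shows
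that the order of $t^{-M}y_{a_M}$ is finite and independent of $M$. But by
\eqref{estE} its limit is $Y(\lim x_M)=0$. This contradiction shows that
$y=0$.
\end{proof}

\section{Central Extensions}

Let $\pi:\G\to\N$ be a central extension of profinite groups with kernel of
order $2$, and put $\G_i=\pi^{-1}(\N_i)$. A tilde denotes a lift to $\G$.
Commutators and squares of lifts do not depend on the lifts chosen.

\subsection{Outline}
We attach to $\G$ an integer, its level, so that only finitely many extensions
have a given level. If the levels were unbounded, we could pass to a limit. At
level $w$ we keep two pieces of information: the squares of elements of depth
near $w/2$, and the action of $\N$ on elements of depth near $w$. In the limit
these become a quadratic form and a cocycle on the modules of \S2.2, and the
approximate formulas \eqref{taylor} become exact. The results of \S2 then
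determine the limit. From this we find that almost all of the extensions have
smaller level than we assumed.

\subsection{Levels and Limits}

\subsubsection{The Level}
Let $\lambda:\G_m\to\F_2$ be a continuous homomorphism that is nontrivial on
$\ker\pi$, and let $W\geq m-1$. Say that $\lambda$ has {\em weight at most}
$W$ if
\begin{align*}
\lambda([x,y])&=0&&\text{for }x\in\G_i,\ y\in\G_j,\ i+j>W,\\
\lambda(x^2)&=0&&\text{for }x\in\G_i,\ 2i>W.
\end{align*}
The {\em level} of $\G$ is the least $w$ for which some $\lambda$ on
$\G_{w+1}$ has weight at most $w$.

The level is finite. Indeed, choose an open normal subgroup $\mathcal U$ of
$\G$ that meets $\ker\pi$ trivially, and $m$ with
$\N_m\subseteq\pi(\mathcal U)$. The character of $\G_{2m+1}$ with kernel
$\mathcal U\cap\G_{2m+1}$ has weight at most $2m$.

If $\lambda$ on $\G_{w+1}$ has weight at most $w$, its kernel is normal in
$\G$ and maps isomorphically onto $\N_{w+1}$. So the class of $\G$ is inflated
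from the finite group $\N/\N_{w+1}$. To prove Theorem~\ref{main}, it is
therefore enough to show that the levels are bounded.

\subsubsection{Pairs}
Let $\nu\in8\Z_2$. A {\em pair} $(Q,z)$ consists of a bounded quadratic form
$Q$ on $D_{-2}(\nu)$ and additive maps $z_g:D_{-2}(2\nu)\to\F_2$, one for each
$g\in\N$, such that
\begin{align}
z_g(x)&=0\quad\text{whenever $\ord x+d(g)$ is large enough},\label{P1}\\
z_{f\circ g}(x)&=z_f(x)+z_g(x^f),\label{P2}\\
Q(v^g)&=Q(v)+z_g(vv').\label{P3}
\end{align}
Each continuous additive map $\ell:D_{-2}(2\nu)\to\F_2$ gives a {\em trivial
pair},
$$Q(v)=\ell(vv'),\qquad z_g(x)=\ell(x^g)-\ell(x).$$

\subsubsection{Passage to the Limit}\label{limit}
Suppose that there is a sequence of extensions $\G$ whose levels $w$ tend to
infinity. We omit the index of the sequence, and we ignore finitely many of
its members whenever convenient. Put
$$m=\lceil2w/5\rceil,\qquad n=8\lfloor w/16\rfloor,\qquad\nu=\lim n\in8\Z_2.$$
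So $0\leq w-2n<16$, while $n-m$ and $3m-w$ tend to infinity.

Choose $\lambda$ on $\G_{w+1}$ of weight at most $w$. The group
$\G_{2m}/\ker\lambda$ is elementary abelian, so $\lambda$ extends to
$\G_{2m}$. In the following construction we use only that $\lambda$ is defined
on $\G_{2m}$ and has weight at most $2n+C$, with $C$ fixed along the sequence.

For $v\in\N_m$, $x\in\N_{2m}$ and $g\in\N$, set
$$Q^\lambda(v)=\lambda(\tilde v^2),\qquad
z^\lambda_g(x)=\lambda([\tilde x,\tilde g])
=\lambda(\tilde x^{\tilde g})-\lambda(\tilde x).$$
The map $z_g^\lambda$ is a homomorphism, and $z_g^\lambda(x)=0$ if
$d(x)+d(g)>2n+C$. Directly from the definitions,
$$z^\lambda_{f\circ g}(x)=z^\lambda_f(x)+z^\lambda_g(x^f),\qquad
Q^\lambda(v^g)=Q^\lambda(v)+z^\lambda_g(v\circ v).$$
Because $3m>2n+C$, conjugation by $\G_m$ preserves $\lambda$. So
$\lambda([\tilde u,\tilde v])$ is biadditive on $\N_m$, and the identity
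$(\tilde u\tilde v)^2=\tilde u^2\tilde v^2[\tilde v,\tilde u]^{\tilde v}$
gives
\begin{equation}\label{polar}
Q^\lambda(u\circ v)=Q^\lambda(u)+Q^\lambda(v)+\lambda([\tilde u,\tilde v]).
\end{equation}
Thus $Q^\lambda$ is a quadratic form on $\N_m/\N_{2m}$. Its polar form
vanishes when $d(u)+d(v)>2n+C$.

Now, for $F\in K$, define
$$Q(FT^\nu)=\lim Q^\lambda(t+t^nF),\qquad
z_g(FT^{2\nu})=\lim z^\lambda_g(t+t^{2n}F).$$
If $\ord F$ is bounded below, the values on the right depend on $F$ only
modulo a fixed power of $t$, and on $g$ only modulo a fixed $\N_i$. Also
$(g/t)^n$ tends to $(g/t)^\nu$, and $n$ is even. So \eqref{taylor} and the
identities above show that $(Q,z)$ is a pair. We call it the {\em limit pair}
of the sequence $\lambda$.

\subsection{The Structure of Pairs}
We use the map $\varrho$ and the pairing $\langle\ ,\ \rangle$ of Appendix A.

\begin{prop}\label{pairs}
After adding a trivial pair, every pair has the form
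\begin{equation}\label{normal}
Q=0,\qquad z_g(x)=\langle\varrho^2(x^g),\,c\,r_g\rangle,
\end{equation}
where $c$ is a constant of $K_{-\nu/2}$.
\end{prop}
\begin{proof}
We push $Q$ down along the two surjections
$$D_{-2}(\nu)\overset{\varrho}{\longrightarrow}D_0(\nu/2)
\overset{\varrho}{\longrightarrow}D_1(\nu/4).$$
The kernel of each consists of the squares.

\smallskip
\noindent{\em Step 1: Descend to $D_0(\nu/2)$.}
Let $\beta$ be the polar form of $Q$. By \eqref{P3},
\begin{equation}\label{betaeq}
\beta(u^g,v^g)=\beta(u,v)+z_g(uv'+u'v).
\end{equation}
Since $vv'=0$ for a square $v$, the form $U\mapsto Q(U^2)$ on $D_{-1}(\nu/2)$
is invariant. It is zero by Lemma~\ref{quad}. Therefore
$\beta(U^2,v)=\kappa(U,\varrho v)$, where $\kappa(U,X)=\beta(U^2,tX^2)$ is a
bounded form on $D_{-1}(\nu/2)\times D_0(\nu/2)$. Now \eqref{betaeq} reads
\begin{equation}\label{kappa}
\kappa(U^g,X^g)=\kappa(U,X)+z_g(U^2X^2).
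\end{equation}
The trivial pair of $\ell$ does not change $Q$ on squares, and it adds
$\ell(U^2X^2)$ to $\kappa(U,X)$. So we may assume that
$\kappa(U,T^{\nu/2})=0$ for all $U$.

Suppose that $\kappa\neq0$, with top weight $W$, and let
$\ord U+\ord X=W-1$. The operator $\gamma-1$ raises the order of $U$ by one,
and that of $X$ by at least two. So \eqref{kappa} gives
$\kappa(tU,X)=z_\gamma(U^2X^2)$. The right side depends only on the product
$UX$. We may therefore replace $(U,X)$ by $(UXT^{-\nu/2},T^{\nu/2})$, and we
find $\kappa(tU,X)=0$. This contradicts the definition of $W$.

So $\kappa=0$. Then $Q$ is unchanged when a square is added to its argument,
and $z_g$ kills squares by \eqref{kappa}. Write $Q=Q_1\circ\varrho$ and
$z_g=z_{1,g}\circ\varrho$. The form $Q_1(X)=Q(tX^2)$ is bounded. Since
$\varrho(vv')=(\varrho v)^2$, we have
\begin{equation}\label{Q1}
Q_1(X^g)=Q_1(X)+z_{1,g}(X^2)\qquad(X\in D_0(\nu/2)).
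\end{equation}
From now on we add only trivial pairs with $\ell=\ell_1\circ\varrho$. Such a
pair adds $\ell_1(X^2)$ to $Q_1(X)$.

\smallskip
\noindent{\em Step 2: Descend to $D_1(\nu/4)$.}
By \eqref{Q1}, the polar form $\beta_1$ of $Q_1$ is invariant. We claim that
$\beta_1(S,X)=0$ whenever $S$ is a square.

If not, let $W$ be the top weight of $\beta_1$ restricted to such arguments,
and let $\ord S+\ord X=W$. Choose $d\in\{1,2\}$ so that $\ord X-d$ is odd. Put
$g=t+t^{d+1}$ and $X_1=t^{-d}X$. Then $X_1^g-X_1$ has the same leading term as
$X$, while $S^g-S$ is a square of order at least $\ord S+2d$. So
$$0=\beta_1(S^g,X_1^g)-\beta_1(S,X_1)=\beta_1(S,X).$$
This contradiction proves the claim.

In particular $Q_1$ is additive on squares. Choose $\ell_1$ with
$\ell_1(S^2)=Q_1(S)$ for all squares $S$, and add its trivial pair. Then
$Q_1=Q_2\circ\varrho$ for a bounded quadratic form $Q_2$ on $D_1(\nu/4)$. By
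\eqref{Q1}, each $z_{1,g}$ now kills fourth powers.

\smallskip
\noindent{\em Step 3: Determine the cocycle.}
Write $z_{1,g}(X)=\langle X^g,\omega_g\rangle$ with $\omega_g\in D_2(-\nu)$.
By \eqref{P1} and \eqref{P2}, $\omega$ is a cocycle. By \eqref{adj}, the
vanishing on fourth powers means that $\varrho^2\omega_g=0$. So
$$\omega_g=y_g^2+t\,\xi_g^4,\qquad y_g\in D_1(-\nu/2),\quad
\xi_g\in D_1(-\nu/4).$$
Since $\varrho\,\omega_g=\xi_g^2$, the map $\xi$ is a cocycle.

The trivial pair of $\ell_1=\langle\,\cdot\,,tx^4\rangle$ changes $\xi$ by the
coboundary of $x$. This $\ell_1$ kills fourth powers, so the result of Step 2
is preserved. By Proposition~\ref{cocycle}, we may thus assume that $\xi=c_0r$
for a constant $c_0$.

Because $g=A_g^2+tB_g^2$, we have in $D_2(-\nu)$
$$(t\,\xi_f^4)^g=t\,(\xi_f^{\,g})^4+\bigl(A_gB_g\,\xi_f(g)^2\bigr)^2.$$
So the cocycle identity for $\omega$ becomes
$$y_{f\circ g}=y_f^{\,g}+y_g+c_0^2\,A_gB_g\,r_f(g)^2.$$
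Apply Proposition~\ref{cocycle} again. It shows that $c_0=0$, and that $y$ is
the sum of a coboundary and $cr$ for a constant $c$. We remove the coboundary
with an $\ell_1$ of the form $\langle\,\cdot\,,x^2\rangle$. This kills
squares, so it leaves $Q_1$ unchanged. By \eqref{adj}, $z$ is now as in
\eqref{normal}.

Finally $\omega_g=y_g^2$, so $z_{1,g}$ kills squares. By \eqref{Q1}, $Q_2$ is
invariant. So $Q_2=0$ by Lemma~\ref{quad}.
\end{proof}

\subsection{Lowering the Level}
We return to the sequence of \S\ref{limit} and derive a contradiction.

\subsubsection{A Better Choice of $\lambda$}
Let $\ell$ give the trivial pair that Proposition~\ref{pairs} adds to the
limit pair. By \eqref{taylor}, the formula
$t+t^{2n}F\mapsto\ell(FT^{2\nu})$ defines a character of $\N_{2m}$. It
vanishes on $\N_{2n+C}$ for a fixed $C$. Add its pullback to $\lambda$. The
new $\lambda$ again has weight at most $2n$ plus a fixed constant, and its
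limit pair is \eqref{normal}.

Fix $R\geq6$, with $R\geq6+4\ord c$ if $c\neq0$. The following two statements
amount to a fixed finite set of conditions, each true in the limit. So both
hold for almost all members of the sequence:
\begin{align}
Q^\lambda(v)&=0&&\text{for }v\in\N_{n-R},\label{W1}\\
z_g^\lambda(x)&=\langle\varrho^2((FT^{2\nu})^g),\,c\,r_g\rangle
&&\text{for }g\in\N,\ x=t+t^{2n}F\in\N_{2n-R}.\label{W2}
\end{align}
Fix such a member, with $w$ large. Let $W\geq w-1$ be least such that
$\lambda$ has weight at most $W$. Since the level is $w$, we have $W\geq w$.
We will show that $\lambda$ has weight at most $W-1$, which is the
contradiction we want.

Squares are taken care of by \eqref{W1}. Put
$b(u,v)=\lambda([\tilde u,\tilde v])$. For $i+j=W$ this induces a biadditive
form
$$b_{i,j}:\N_i/\N_{i+1}\times\N_j/\N_{j+1}\to\F_2,$$
and $b(u,v)=b(v,u)$. It remains to show that every $b_{i,j}$ is zero.

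We need one identity. Let $e=2$ or $4$, and let $u\in\N_i$ and $v\in\N_j$ with
$i+j=W-e$. Suppose that $u^*=[u,\gamma]$ lies in $\N_{i+e}$ and that
$v^*=[v,\gamma]$ lies in $\N_{j+e}$. For any lifts,
$$[\tilde u,\tilde v]^{\tilde\gamma}
=[\tilde u\tilde u^*,\tilde v\tilde v^*]
=\bigl([\tilde u,\tilde v^*]\,[\tilde u,\tilde v]^{\tilde v^*}\bigr)^{\tilde u^*}
\,[\tilde u^*,\tilde v^*]\,[\tilde u^*,\tilde v]^{\tilde v^*}.$$
Each commutator on the right lies in $\G_{W-e}$, where conjugation by an
element of depth greater than $e$ preserves $\lambda$. Also $b(u^*,v^*)=0$.
Therefore
\begin{equation}\label{move}
b(u^*,v)+b(u,v^*)=z^\lambda_\gamma([u,v]).
\end{equation}

\subsubsection{The Four Cases}
Let $i+j=W$. By symmetry, the following cases cover every $b_{i,j}$.

\smallskip
\noindent{\em Case A: $i\equiv0\bmod4$ and $j$ is even.}
By Lemma~\ref{H}(2) we may take $u=h\circ h$, where $h\in H$ has depth $i/2$.
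We may also take $v\in H$. Then $x=[\tilde h,\tilde v]$ lies in
$\G_{i/2+j+2}$, by Lemma~\ref{H}(3). We have
$[\tilde h^2,\tilde v]=x^2\,[x,\tilde h]^x$, and $\lambda$ kills both factors
because its weight is at most $W$. So $b_{i,j}=0$.

\smallskip
\noindent{\em Case B: $i\equiv j\equiv2\bmod4$ and $i,j\geq6$.}
Suppose that $i\geq10$, and take $u,v\in H$ of depths $i-4$ and $j$. By
Lemma~\ref{H}(5), $u^*$ and $v^*$ have depths $i$ and $j+4$, and the same
coefficients as $u$ and $v$. By Lemma~\ref{H}(3), $[u,v]$ has depth at least
$W+2$, so the right side of \eqref{move} vanishes. Hence $b_{i,j}=0$ if and
only if $b_{i-4,j+4}=0$.

So it suffices to treat one pair $(i,j)$ in this case. We choose one with
$|i-j|\leq4$. There $b_{i,j}=0$, by \eqref{polar} and \eqref{W1}.

\smallskip
\noindent{\em Case C: $i=1$ or $2$.}
If $c=0$, then $b_{i,j}=0$ by \eqref{W2}. Suppose that $c\neq0$, and put
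$W_1=2n-4\ord c$.

We have $\ord\varrho^2((FT^{2\nu})^g)\geq(\ord F-3)/4$, with equality when
$\ord F\equiv3\bmod4$. With \eqref{r}, this shows that the right side of
\eqref{W2} vanishes when $d(g)+d(x)>W_1$.

On the other hand, take $g=h_{t^3}$. It has depth $6$, and $\ord r_g=1$. The
right side of \eqref{W2} is then nonzero for a suitable $x$ of depth $W_1-6$.
So $W\geq W_1$. Equality would contradict Case B, because $4$ divides $W_1$.
Hence $W>W_1$, and \eqref{W2} again gives $b_{i,j}=0$.

\smallskip
\noindent{\em Case D: $i\geq3$ is odd.}
By \eqref{comm}, every element of $\N_i/\N_{i+1}$ is represented by $u^*$ for
some $u\in\N_{i-2}$. Apply \eqref{move} with $e=2$. The right side is a value
of $b_{2,W-2}$, so it vanishes by Case C. Thus $b_{i-2,j+2}=0$ implies
$b_{i,j}=0$. Induction from $i=1$ finishes this case.

\smallskip
So $\lambda$ has weight at most $W-1$, a contradiction. The levels are
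therefore bounded, and $H^2(\N,\F_2)$ is finite. Together with \S2.1, this
proves Theorem~\ref{main}.\qed

\appendix
\section{The Maps Between the Modules}

\noindent{\em Squares}: The map $x\mapsto x^2$ is an additive, injective
$\N$-map $D_j(\mu)\to D_{2j}(2\mu)$.

\smallskip
\noindent{\em The map $\varrho$}: Each $x\in K_{2\mu}$ is uniquely
$x_0^2+tx_1^2$ with $x_0,x_1\in K_\mu$. Put
$$\varrho x=x_1=\sqrt{x'}.$$
Then $\ord\varrho x\geq(\ord x-1)/2$, with equality if $\ord x$ is odd. Since
$g''=0$, we have $\bigl(x(g)(g')^j\bigr)'=x'(g)(g')^{j+1}$. So there is an
exact sequence of $\N$-modules
$$0\longrightarrow D_j(\mu)\xrightarrow{\ x\mapsto x^2\ }D_{2j}(2\mu)
\xrightarrow{\ \varrho\ }D_{j+1}(\mu)\longrightarrow0.$$
For $j=1$, the map $\varrho$ is the Cartier operator.

\smallskip
\noindent{\em The square of a vector field}: For $v\in D_{-2}(\nu)$ we have
$(v^g)'=v'(g)$. So $v\mapsto vv'$ is an equivariant map
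$D_{-2}(\nu)\to D_{-2}(2\nu)$. For even $\nu$, the identity $(vv')'=(v')^2$
gives $\varrho(vv')=(\varrho v)^2$.

\smallskip
\noindent{\em Duality}: For $x\in D_j(\mu)$ and $y\in D_{2-j}(-\mu)$, put
$$\langle x,y\rangle=\Tr_{k/\F_2}\Res(xy\,dt).$$
This pairing is $\N$-invariant, by the invariance of residues. Every
continuous additive map $D_j(\mu)\to\F_2$ is $\langle\,\cdot\,,y\rangle$ for a
unique $y$. Since
$\Res\bigl(x^2(y_0^2+ty_1^2)\,dt\bigr)=\bigl(\Res(xy_1\,dt)\bigr)^2$, we have
\begin{equation}\label{adj}
\langle x^2,y\rangle=\langle x,\varrho y\rangle
\qquad(x\in K_\mu,\ y\in K_{-2\mu}).
\end{equation}

\section{The Cocycle $r$}

Define the divided derivatives $f^{[i]}$ by
$f(t+\epsilon)=\sum f^{[i]}\epsilon^i$, and put
$$S_f=\frac{f'f^{[3]}-(f^{[2]})^2}{(f')^2}.$$
In characteristic $0$ this is one sixth of the classical Schwarzian, and so
$$S_{f\circ g}=S_f(g)\,(g')^2+S_g.$$
For series with linear term $t$, this is an identity between polynomials with
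integer coefficients in the coefficients of $f$ and $g$. So it holds over $k$.
Clearly $S_f\in k[[t]]$ and $\ord S_f\geq d(f)-2$.

For $f=A^2+tB^2$ we have $f'=B^2$, $f^{[2]}=(A')^2+t(B')^2$ and
$f^{[3]}=(B')^2$. Hence $S_f=s_f^2$, where
$$s_f=\frac{BB'+(A')^2+t(B')^2}{B^2}.$$
The derivative of the numerator is $(B')^2+(B')^2=0$. So $s_f$ is itself a
square, say $s_f=r_f^2$. Taking fourth roots in the identity for $S$ gives
$$r_{f\circ g}=r_f(g)B_g+r_g.$$
Thus $r$ is a cocycle with values in $D_1(0)$. The formula for $s_f$ and the
bound on $\ord S_f$ give \eqref{r}.

\end{document}
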